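\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\renewcommand{\u}{{\bf u}}
\renewcommand{\d}{{\bf d}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\va}{\varphi}
\newcommand{\ka}{\kappa}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\nx}{\nabla_{\!\xi}}
\newcommand{\Dx}{\Delta_\xi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
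\newcommand{\G}{{\bf G}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\rr}{\mathsf r}

\title[Self-Similar Solution to Liquid Crystal Flow]
{Backward Self-Similar Solution to the \\ Incompressible Flow of Liquid Crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Leray's problem on backward self-similar solutions is considered for the three-dimensional incompressible flow of nematic liquid crystals with unit director. When the elastic coupling is weak compared with the viscosity, a smooth axisymmetric self-similar solution is constructed, with a velocity profile that decays exactly like $|y|^{-1}$. The Navier-Stokes equations have no such solution. It is also proved that this profile is attained by strong solutions with smooth data of arbitrarily small energy, in the whole space and in every bounded smooth domain. The singularity is of Type I, and the velocity violates every Ladyzhenskaya-Prodi-Serrin condition, including the endpoint one.
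\end{abstract}
\maketitle

\section{Introduction}

Nematic liquid crystals are viscous fluids made of elongated molecules which tend to align with their neighbors. We study the simplified Ericksen-Leslie system for their motion in three dimensions (see \cite{Er,Le,Lin}):
\begin{subequations}\label{e1}
\begin{align}
&\partial_t\u+\u\cdot\nabla\u-\mu\Delta\u+\nabla P=-\lambda\Dv(\nabla\d\odot\nabla\d),\label{e1a}\\
&\partial_t\d+\u\cdot\nabla\d=\gamma(\Delta\d+|\nabla\d|^2\d),\label{e1b}\\
&\Dv\u=0.
\end{align}
\end{subequations}
Here $\u\in\R^3$ is the velocity, $P$ the pressure, $\d\in\mathbb S^2$ the director, and $(\nabla\d\odot\nabla\d)_{ij}=\partial_i\d\cdot\partial_j\d$. The positive constants $\mu,\lambda,\gamma$ measure viscosity, elasticity and the rate of relaxation of the director. The fluid fills a region $\Omega$, which is either $\R^3$ or a bounded smooth domain. We prescribe
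\begin{equation}\label{ibc}
(\u,\d)|_{t=0}=(\u_0,\d_0),\qquad(\u,\partial_\nu\d)|_{\partial\Omega}=(0,0).
\end{equation}
Smooth solutions dissipate the energy $\frac12\int_\Omega(|\u|^2+\lambda|\nabla\d|^2)\,dx$.

Li-Wang \cite{LiW} studied the local existence and uniqueness of strong solutions to \eqref{e1}-\eqref{ibc}, and their global existence for small data. Global weak solutions were constructed by Lin-Lin-Wang \cite{LLW} in dimension two, and by Lin-Wang \cite{LW} in dimension three for directors in a hemisphere. For the Ginzburg-Landau relaxation of \eqref{e1}, Lin-Liu \cite{LL} obtained global classical solutions when the viscosity is large. With the constraint $|\d|=1$, strong solutions can break down. Huang-Lin-Liu-Wang \cite{HLLW} gave two examples. In the first, the velocity is a fixed linear field and the director bubbles along a line. The second rests on a topological obstruction and does not describe the singularity. In dimension two and for small $\lambda$, Lai-Lin-Wang-Wei-Zhou \cite{LLWWZ} constructed solutions that bubble at prescribed points. Bubbling is a Type II phenomenon: it takes place on a scale much smaller than $\sqrt{T-t}$, where $T$ is the blow-up time.

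The singularity suggested by the scaling of \eqref{e1} is of a different kind. Following Leray \cite{Leray}, one looks for a backward self-similar solution
\begin{equation}\label{ss}
\bar\u(x,t)=\frac1{\sqrt{-t}}\,U\Big(\frac x{\sqrt{-t}}\Big),\qquad\bar\d(x,t)=D\Big(\frac x{\sqrt{-t}}\Big),\qquad t<0.
\end{equation}
For $\gamma=1$ the profile has to solve
\begin{subequations}\label{P}
\begin{align}
&\tfrac12(U+y\cdot\nabla U)-\mu\Delta U+\nabla\Pi=-\Dv(U\otimes U+\lambda\nabla D\odot\nabla D),\quad\Dv U=0,\label{P1}\\
&\Delta D+|\nabla D|^2D=(\tfrac12y+U)\cdot\nabla D.\label{P2}
\end{align}
\end{subequations}
The existence of such solutions is closely tied to that of Type I singularities, as pointed out by Bang-Wang \cite{BW}. If $D$ is constant, \eqref{P} is Leray's system. Ne\v cas-R\r{u}\v zi\v cka-\v Sver\'ak \cite{NRS} and Tsai \cite{Ts} showed that it has no nonzero solution in $L^q(\R^3)$, $3\le q<\infty$. Moreover, axisymmetric solutions of the Navier-Stokes equations cannot have Type I singularities \cite{CSTY,KNSS}. Blow-up for the Navier-Stokes equations with a smooth force was recently obtained in \cite{OAI}, and Alp\"oge and Buckmaster have announced a computer-assisted unforced Type I blow-up with a discretely self-similar profile (see the account in \cite{LR}). A solution of the latter kind would also solve \eqref{e1} with a constant director, but by the theorems just quoted it can be neither exactly self-similar nor axisymmetric. For the heat flow of harmonic maps, self-similar solutions from $\R^3$ to $\mathbb S^3$ are known \cite{Fan}. We know of no earlier nontrivial smooth decaying solution of \eqref{P}, where the target is $\mathbb S^2$.

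In this paper we show that Leray's problem has a positive answer for liquid crystals when
$$\ka:=\frac{\lambda}{\mu\gamma}$$
is small, and that the self-similar singularity does form from smooth data of finite energy.

The solution is a collapsing ring. In each half-plane through the axis, $D$ is close to a harmonic map of degree one, concentrated at a scale $\ep$ about a point at distance $R$ from the axis. Such a filament has line tension $4\pi\lambda$. It moves through the fluid with speed equal to its curvature $1/R$, and it also pulls the fluid inwards. By the logarithmic law for slender bodies in Stokes flow \cite{Cox}, the fluid in the core has speed $\beta=\ka R^{-1}\log(1/\ep)$. Thus $\beta$ is of order one, however small $\ka$ is, if $\ep$ is exponentially small. We shall find that the radius and the thickness both shrink like $\sqrt{-t}$ when, to leading order,
\begin{equation}\label{red}
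\frac R2-\frac1R-\beta=0,\qquad\Phi(R,\beta):=1-\frac1{R^2}+\frac\beta{2R}-\frac{\beta^2}3=0.
\end{equation}
The term $\beta^2/3$ comes from the motion of the core relative to the surrounding fluid at all scales between $\ep$ and $1$. System \eqref{red} has a root with $\beta>0$ and none with $\beta=0$, so the fluid is an essential part of the mechanism.

Several tools are borrowed. The splitting into an inner and an outer problem follows the gluing constructions of \cite{DPW,DPPW}; the second of these produces Type II blow-up of the harmonic map flow along a circle of positive radius. The inner operator is inverted through the first order factorization which goes back to \cite{Bo}. The passage to finite energy, by adjusting finitely many unstable modes, is in the spirit of \cite{CRS}, and the treatment of the boundary is related to \cite{ABC}.

The remaining sections are arranged as follows. Section 2 contains the main results, and Section 3 the linear estimates. In Section 4 we solve \eqref{P} up to two Lagrange multipliers. In Section 5 we show that the multipliers vanish. In Section 6 we construct the solutions of finite energy.

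\section{Main Results}

In this section we fix the notation and state our two theorems. Replacing $t$ by $\gamma t$ and $\u$ by $\u/\gamma$ turns $(\mu,\lambda,\gamma)$ into $(\mu/\gamma,\lambda/\gamma^2,1)$ and leaves $\ka$ unchanged. From now on $\gamma=1$, so that $\lambda=\ka\mu$.

Write $y=(r\cos\theta,r\sin\theta,z)$, with the frame $e_r,e_\theta,e_3$. Given $R\in[3,6]$ and $\ep>0$, put
$$\xi=r-R+iz=\rho e^{i\vartheta},\qquad\sigma=\sqrt{\rho^2+\ep^2}.$$
Thus $\rho$ is the distance to the \emph{ring} $\{r=R,\ z=0\}$. Fix a smooth function $\eta=\eta(\rho)$ with values in $[0,1]$, equal to $1$ for $\rho\le1$ and to $0$ for $\rho\ge2$, and let $\eta_l=\eta(\rho/l)$. The symbols $\nx$, $\Dx$, $\Dv_\xi$, $\partial$, $\bar\partial$ and $dA$ refer to the $\xi$-plane. A vector $b_re_r+b_ze_3$ is identified with $b=b_r+ib_z$, so that $b\cdot\nx=b\partial+\bar b\bar\partial$. Dot products of complex vectors are bilinear.

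\begin{Definition}
A complex function $g(r,z)$ is \emph{symmetric} if $g(r,-z)=\overline{g(r,z)}$. A vector field $U$ is \emph{symmetric} if its components $U_r,U_\theta,U_z$ do not depend on $\theta$, and $U_r+iU_z$ and $iU_\theta$ are symmetric.
\end{Definition}

We look for the director in the stereographic form
\begin{equation}\label{D}
D=\frac{(2W,\,1-|W|^2)}{1+|W|^2}\in\mathbb C\times\R,\qquad W=\ep\,g(r,z)e^{i\theta}.
\end{equation}
The function $g=1/\xi$ corresponds to a planar harmonic map of degree one and size $\ep$. Our existence result for \eqref{P} is the following.

\begin{Theorem}\label{T1}
For every $M\ge1$ there is $\ka_0>0$ with the following property. If $\mu\ge1/M$, $\lambda\le M$ and $\ka\le\ka_0$, then \eqref{P} has a smooth solution $(U,D):\R^3\to\R^3\times\mathbb S^2$ such that:
\begin{enumerate}
\item $(1+|y|)(|U|+|\nabla D|)$ is bounded, and $U=U_\infty+O(|y|^{-3})$ at infinity, where $U_\infty$ is smooth on $\R^3\setminus\{0\}$, homogeneous of degree $-1$, and not identically zero;
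\item $U$ is symmetric, $D$ has the form \eqref{D} with $g$ symmetric, and for suitable $R$ and $\ep$ the set $D^{-1}(-e_3)$ is the ring and
$$\Big|U-\frac\ka R\,\eta\log\sigma\;e_r\Big|\le\frac{C(M)\,\ka}{1+|y|};$$
\item as $\ka\to0$, we have $\sup_{\rho\le\sqrt\ep}|\xi g-1|\to0$ and
$$R^2\to\frac{19+\sqrt{273}}2,\qquad\ka\log\frac1\ep\to\frac{15+\sqrt{273}}4.$$
\end{enumerate}
\end{Theorem}

The corresponding solution \eqref{ss} has finite energy on bounded sets only. The next theorem shows that it is nevertheless the profile of a singularity for \eqref{e1}-\eqref{ibc}.

\begin{Theorem}\label{T2}
Let $\mu,\lambda,U,D$ be as in Theorem \ref{T1}, and let $\bar\u,\bar\d$ be given by \eqref{ss}. Let $\Omega$ be $\R^3$ or a bounded smooth domain, $x_0\in\Omega$ and $\delta>0$. Then there are $T<\infty$ and a solution $(\u,\d)$ of \eqref{e1}-\eqref{ibc}, smooth on $\overline\Omega\times[0,T)$ and with initial energy less than $\delta$, such that for $t$ near $T$:
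\begin{enumerate}
\item for some $a<\frac15$,
$$\big\|(\u,\nabla\d)(\cdot,t)-(\bar\u,\nabla\bar\d)(\cdot-x_0,t-T)\big\|_{L^5(\Omega)}\le C(T-t)^{-a};$$
\item $\|\u(t)\|_{L^\infty}+\|\nabla\d(t)\|_{L^\infty}\le C(T-t)^{-1/2}$;
\item $\|\u(t)\|_{L^q}\ge c\,(T-t)^{-\frac12+\frac3{2q}}$ for $3<q\le\infty$, and
$$\|\u(t)\|_{L^3}\ge c\,|\log(T-t)|^{1/3}.$$
\end{enumerate}
\end{Theorem}

Since the $L^5$ norms of $\bar\u$ and $\nabla\bar\d$ are multiples of $|t|^{-1/5}$, part (1) says that the rescaled solution converges to $(U,D)$. By part (3), $\u\notin L^p(0,T;L^q)$ whenever $\frac2p+\frac3q=1$, including the endpoint $q=3$ of \cite{ESS}.

\begin{Remark}
The hypotheses hold for any fixed $\lambda$ and all large $\mu$, and for any fixed $\mu$ and all small $\lambda$. In particular, no viscosity is large enough to prevent self-similar blow-up. The case where $\ka$ is not small, such as $\mu=\lambda=\gamma=1$, is not covered, and we make no claim of stability.
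\end{Remark}

\section{Linear Estimates}

In this section we solve three linear problems: the linearized harmonic map equation near the ring, a drift-diffusion equation on $\R^3$, and the Stokes system in similarity variables. Until Section \ref{far}, constants $C$ depend only on $M$. A primed quantity is evaluated at the variable of integration.

We begin with the inner problem. Let
$$\cL\chi=\Dx\chi-\frac{8\bar\xi}{\sigma^2}\,\bar\partial\chi=4\sigma^4\,\partial(\sigma^{-4}\bar\partial\chi),\qquad\Lambda=\log\frac{2\sigma}\ep.$$

\begin{Lemma}\label{l1}
Let $F$ be a symmetric function on $\mathbb C$ with $|F|\le\Lambda$ and
\begin{equation}\label{mom}
\int\sigma^{-4}F\,dA=\int\sigma^{-4}\bar\xi F\,dA=0.
\end{equation}
Then $\cL\chi=F$ has a symmetric solution, linear in $F$ and in $W^{2,q}_{\rm loc}$ for all $q<\infty$, such that $\chi(0)=0$ and $|\chi|+\sigma|\nx\chi|\le C\sigma^2\Lambda^3$.
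\end{Lemma}

\begin{proof}
By scaling we may take $\ep=1$. It suffices to solve $\bar\partial\chi=h$, where
$$h(\xi)=\frac{\sigma^4}{4\pi}\int\frac{F'}{\sigma'^4(\bar\xi-\bar\xi')}\,dA'.$$
For $\rho\ge1$, \eqref{mom} allows us to insert the factor $\bar\xi'^2/\bar\xi^2$ in the integral. Hence $|h|\le C\sigma\Lambda^2$ everywhere. Put
$$\chi(\xi)=\frac1\pi\int h'\Big[\frac1{\xi-\xi'}+\frac1{\xi'}+{\bf 1}_{\rho'>1}\Big(\frac\xi{\xi'^2}+\frac{\xi^2}{\xi'^3}\Big)\Big]dA'.$$
For $\rho'>2\sigma$ the bracket is $O(\rho^3/\rho'^4)$, and for $\rho'\le2\sigma$ we estimate its terms separately. This gives $|\chi|\le C\sigma^2\Lambda^3$. Since $|\Dx\chi|\le C\Lambda^2$, interior estimates on discs of radius $\sigma/2$ give the remaining assertions.
\end{proof}

Let $\Gamma$ be the heat kernel and $\cO$ the Oseen tensor, both for unit viscosity. We recall (cf.\ \cite{So}) that $|\nabla^j\Gamma|+|\nabla^j\cO|\le C_j(|x|+\sqrt t)^{-3-j}$ and
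$$\int_0^\infty\cO(x,t)\,dt=\mathcal E(x):=\frac1{8\pi}\Big(\frac I{|x|}+\frac{x\otimes x}{|x|^3}\Big).$$
Duhamel's formula for a self-similar source $G$, taken from time $-\infty$ to time $-1$, leads to the potential
$$\mathcal K_\nu G(y)=\int_1^\infty\!\!\int_{\R^3}\frac{\sqrt s\,|G(y')|}{\big(|y-\sqrt s\,y'|+\sqrt{\nu(s-1)}\big)^4}\,dy'ds.$$
If $|G|$ is axisymmetric and $\nu\ge1/M$, then
\begin{equation}\label{K}
\mathcal K_\nu G(y)\le\frac C\nu\Big(\int_{\rho'\le2}\frac{|G'|}{|\xi-\xi'|}\,dA'+\frac1{1+\rho}\,\sup_{\rho'\ge2}\rho'^2|G'|\Big).
\end{equation}
Indeed, for the part $\rho'\ge2$ we substitute $x'=\sqrt s\,y'$ and integrate first in $s$, which leaves $C\nu^{-1}\int|y-x'|^{-2}(1+|x'|^2)^{-1}dx'$ times the supremum. For $\rho'\le2$ we have $|y'|\le8$, so
\begin{equation}\label{cmp}
|y-\tau y'|+\sqrt{\nu(s-1)}\simeq|y-y'|+\sqrt{\nu(s-1)}\qquad(1\le\tau\le\sqrt s).
\end{equation}
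The integral in $s$ is then at most $C\nu^{-1}(|y-y'|^{-2}+|y-y'|^{-1})$. We integrate this in $\theta'$, using
\begin{equation}\label{dist}
|y-y'|^2=|\xi-\xi'|^2+4rr'\sin^2\tfrac12(\theta-\theta').
\end{equation}

We turn to the outer problem. Given a bounded symmetric vector field $X$, define an operator $\cA$ on functions of $(r,z)$ by
\begin{equation}\label{A}
e^{i\theta}\cA\va=\big(\Delta-(\tfrac12y+X)\cdot\nabla\big)(\va e^{i\theta}).
\end{equation}

\begin{Lemma}\label{l2}
There is $\delta_0>0$ with the following property. Suppose that $|X|\le\delta_0\rho^{-1/2}$ for $\rho\le2$ and $|X|\le\delta_0\rho^{-1}$ for $\rho\ge2$. Let $0<l\le\frac12$, and let $H$ be symmetric with $|H|\le(\rho+l)^{-2}$. Then $\cA\va=H$ has a unique solution for which $(1+\rho)|\nabla(\va e^{i\theta})|$ is bounded. It is symmetric, $\va e^{i\theta}\in W^{2,q}_{\rm loc}(\R^3)$ for all $q<\infty$, and
$$(\rho+l)|\nabla(\va e^{i\theta})|\le C|\log l|,\qquad|\va|\le C|\log l|^2.$$
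\end{Lemma}

\begin{proof}
Write $w=\va e^{i\theta}$ and $\|w\|=\sup(\rho+l)|\nabla w|$. Since $|w|=|\partial_\theta w|\le r|\nabla w|$, we have $|w|\le C\|w\|$ for $\rho\ge1$. Integrating the gradient gives $|w|\le C|\log l|\,\|w\|$ for $\rho\le1$.

Let $X=0$. A solution is
$$w(y)=-\int_1^\infty\!\!\int\big[\Gamma(y-\sqrt s\,y',s-1)-\Gamma(\sqrt s\,y',s-1)\big]\sqrt s\,H'e^{i\theta'}dy'ds.$$
The subtracted term has zero integral in $y'$, so $we^{-i\theta}$ does not depend on $\theta$. We have $|\nabla w|\le C\mathcal K_1H$, and \eqref{K} gives $\|w\|\le C|\log l|$. If $H=0$ and $\|w\|<\infty$, then $w(x/\sqrt{-t})$ is a bounded ancient solution of the heat equation. It is therefore constant, and the constant is zero.

In general, \eqref{K} and the bound
$$\int_{\rho'\le2}\frac{dA'}{|\xi-\xi'|\,\rho'^{1/2}(\rho'+l)}\le\frac C{\rho+l}$$
show that $(\rho+l)\mathcal K_1(X\cdot\nabla w)\le C\delta_0\|w\|$. Existence and uniqueness follow from the contraction principle.
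\end{proof}

Finally, let $f$ be a bounded vector field supported in $\{\rho\le2\}$, and let $\cF$ be a tensor with $|\cF|\le C(1+|y|)^{-2}$. Duhamel's formula gives the divergence-free solution
$$\cS[f,\cF](y)=\int_1^\infty\!\!\int\big(\cO f'+\sqrt s\,\nabla\cO:\cF'\big)\,dy'ds$$
of $\frac12(U+y\cdot\nabla U)-\mu\Delta U+\nabla\Pi=f+\Dv\cF$, where the kernels are evaluated at $(y-\sqrt s\,y',\mu(s-1))$. It is locally H\"older continuous, and $\cS$ commutes with rotations.

\begin{Lemma}\label{l3}
We have
$$|\cS[f,\cF](y)|\le\frac C\mu\int\frac{|f'|}{|y-y'|}\,dy'+C\mathcal K_\mu\cF(y).$$
If $f$ is symmetric and $f_\theta=0$, then for $\rho\le\frac52$, in cylindrical components,
$$\Big|\cS[f,0](y)-\frac1{4\pi\mu}\int f'\log\frac1{|\xi-\xi'|}\,dA'\Big|\le\frac C\mu\int|f|\,dA.$$
\end{Lemma}

\begin{proof}
The first bound follows from \eqref{cmp}. By \eqref{cmp} and $\sqrt s-1\le(s-1)^{3/4}$, we also have
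$$\Big|\int_1^\infty\cO(y-\sqrt s\,y',\mu(s-1))\,ds-\frac1\mu\mathcal E(y-y')\Big|\le\frac C{\mu|y-y'|^{1/2}},$$
and the right side has a bounded integral in $\theta'$. It remains to integrate $\mathcal E(y-y')f(y')$. By \eqref{dist},
$$\int\frac{r'\,d\theta'}{8\pi|y-y'|}=\frac1{4\pi}\log\frac1{|\xi-\xi'|}+O(1).$$
The frames at $y$ and $y'$ differ by $O(|y-y'|)$. The term with $x\otimes x$ contributes $O(|f'|)$, because $|(y-y')\cdot f(y')|\le C(|\xi-\xi'|+|\theta-\theta'|^2)|f'|$ when $f_\theta=0$.
\end{proof}

\section{The Modified Problem}

In this section we solve \eqref{P} with a drift that is modified by two Lagrange multipliers. We define an approximate profile, estimate the new errors that it produces, and apply a fixed point theorem. Throughout, $\ka$ is small, and $o(1)$ refers to $\ka\to0$, uniformly in everything else.

\subsection{Construction of approximate profiles}
For $(R,\beta)\in[3,6]\times[\frac32,\frac52]$ set
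$$L=\frac{\beta R}\ka,\qquad\ep=e^{-L},\qquad\ell=\sqrt\ep,\qquad U_0=\frac\ka R\,\eta\log\sigma\;e_r.$$
The symbol $L^C$ stands for a fixed power of $L$. Besides $(R,\beta)$, the unknowns are a continuous symmetric vector field $\tilde U$ and symmetric measurable functions $F$ and $H$, subject to
\begin{equation}\label{set}
|\tilde U|\le\frac{\ka^{2/3}}{1+|y|},\qquad|F|\le\ep^{1/3},\qquad|H|\le\frac{L^3}{(\rho+\ell)^2}.
\end{equation}
Put $U=U_0+\tilde U$ and
$$b=\frac{r+iz}2-\frac1r+U_r+iU_z,\qquad\hat b=b-c_1\eta_\ka-c_2\,\eta_\ep\frac\xi\ep.$$
For $\rho\le1$,
\begin{equation}\label{b}
b=\frac R2-\frac1R-\beta+\frac\ka R\log\frac\sigma\ep+O(\ka^{2/3}+\rho).
\end{equation}
We choose $c_1,c_2\in\R$ so that $\eta_\ell(\hat b+F)$ satisfies \eqref{mom}. The first condition involves only $c_1$ and the second only $c_2$. Radial terms do not contribute to the second, and the coefficient of $c_2$ in it is $-C_1/\ep$, where
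$$C_1=\int\eta_\ep\rho^2\sigma^{-4}dA$$
is a positive absolute constant. Hence
\begin{equation}\label{c}
c_1=\frac R2-\frac1R-\beta+O(\ka^{2/3}),\qquad c_2=O(\ka^{2/3}).
\end{equation}
It follows that
\begin{equation}\label{bhat}
|\hat b|\le C\quad(\rho\le2),\qquad|\hat b|\le C\ka^{2/3}\Lambda\quad(\rho\le2\ell).
\end{equation}

Let $X=U+(\hat b-b)$ and $V=\frac12y+X$. The field $X$ is bounded by $C$, and for $\rho\ge2\ka$ it equals $U$. So it satisfies the hypothesis of Lemma \ref{l2}, with $C\sqrt\ka$ in place of $\delta_0$. The operator \eqref{A} is
$$\cA=\Dx-\hat b\cdot\nx-m,\qquad m=\frac1{r^2}+\frac{iU_\theta}r.$$
We solve $\cL\chi=\eta_\ell(\hat b+F)$ and $\cA\va=H$ by Lemmas \ref{l1} and \ref{l2}. Both $\chi$ and $\tilde\chi=\eta_\ell\chi$ satisfy
\begin{equation}\label{chi}
|\chi|+\sigma|\nx\chi|\le C\ka^{2/3}\sigma^2\Lambda^3,
\end{equation}
and
\begin{equation}\label{phi}
(\rho+\ell)|\nabla(\va e^{i\theta})|\le CL^4,\qquad|\va|\le CL^5.
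\end{equation}
Define $D$ by \eqref{D} with
$$g=\frac\eta\zeta+\va,\qquad\zeta=\xi+\tilde\chi.$$
Since $\tilde\chi(0)=0$ and $|\nx\tilde\chi|\le L^C\ell$, we have $|\zeta|=(1+o(1))\rho$. For $\rho\le1$ put
$$N=1+\zeta\va,\qquad S=|\zeta|^2+\ep^2|N|^2,\qquad\omega=\nx\zeta-\zeta^2\nx\va.$$
Then $g=N/\zeta$ and $\nx g=-\omega/\zeta^2$. Near the ring $1/g=\zeta/N$ is regular, so $D\in W^{2,q}_{\rm loc}(\R^3)$ for all $q<\infty$. From \eqref{chi} and \eqref{phi},
\begin{equation}\label{S}
S\ge\sigma^2/C,\qquad|S-\sigma^2|\le L^C\sigma^3,\qquad|\omega-\nx\xi|\le L^C\sigma\qquad(\rho\le1).
\end{equation}

In the coordinate $W$, the tension field of $D$ is $\Delta W-2\overline W(1+|W|^2)^{-1}\nabla W\cdot\nabla W$. Thus the modified equation
\begin{equation}\label{mod}
\Delta D+|\nabla D|^2D=V\cdot\nabla D
\end{equation}
is equivalent to
\begin{equation}\label{g}
\cA g=\cM(g):=\frac{2\ep^2\bar g}{1+\ep^2|g|^2}\Big(\nx g\cdot\nx g-\frac{g^2}{r^2}\Big)\qquad(\rho>0).
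\end{equation}
For $\rho\le1$ we have
\begin{align*}
-\zeta^2\cA(1/\zeta)&=\Dx\zeta-\frac2\zeta\,\nx\zeta\cdot\nx\zeta-\hat b\cdot\nx\zeta+m\zeta,\\
\zeta^2\cM(g)&=\frac{2\ep^2\bar N}S\Big(\frac{\omega\cdot\omega}\zeta-\frac{\zeta N^2}{r^2}\Big).
\end{align*}
We add these, using $S-\ep^2\bar N=\zeta(\bar\zeta+\ep^2\bar N\va)$ and $\nx\zeta\cdot\nx\zeta=4\partial\zeta\,\bar\partial\tilde\chi$. The pole cancels, and
\begin{equation}\label{id}
-\zeta^2\big(\cA(1/\zeta)-\cM(g)\big)=\cL\tilde\chi-\hat b-F^+\qquad(0<\rho\le2\ell),
\end{equation}
where
\begin{equation}\label{F+}
\begin{split}
F^+={}&8\Big(\frac{\bar\zeta+\ep^2\bar N\va}S\,\partial\zeta-\frac{\bar\xi}{\sigma^2}\Big)\bar\partial\tilde\chi+\hat b\cdot\nx\tilde\chi-m\zeta\\
&+\frac{2\ep^2\bar N\zeta}S\Big(2\nx\zeta\cdot\nx\va-\zeta^2\nx\va\cdot\nx\va+\frac{N^2}{r^2}\Big).
\end{split}
\end{equation}
We set $F^+=0$ for $\rho>2\ell$, and
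$$H^+=\begin{cases}\zeta^{-2}\big([\cL,\eta_\ell]\chi-(1-\eta_\ell^2)(\hat b+F^+)\big),&\rho\le2\ell,\\ \cM(g)-\cA(\eta/\xi),&\rho>2\ell.\end{cases}$$
Note that $H^+=0$ for $\rho\le\ell$. By \eqref{id}, if $F^+=F$ and $H^+=H$, then \eqref{g} holds.

For the velocity, let $\cT=\nabla D\odot\nabla D-\frac12|\nabla D|^2I$ and
\begin{equation}\label{f}
f=-\lambda\big(\eta\,(\nabla D)^\top(V\cdot\nabla D)+\cT\nabla\eta\big),\qquad\cF=-U\otimes U-\lambda(1-\eta)\cT.
\end{equation}
Since $\Dv\cT=(\nabla D)^\top\Delta D$, equation \eqref{mod} implies
\begin{equation}\label{force}
f+\Dv\cF=-\Dv(U\otimes U+\lambda\cT).
\end{equation}
We put $\tilde U^+=\cS[f,\cF]-U_0$. Finally, $R^+$ is the point of $[3,6]$ nearest to $R-c_1$, and $\beta^+$ is the point of $[\frac32,\frac52]$ nearest to $\beta+c_2$. All these operations preserve symmetry.

\subsection{Uniform estimates}

\begin{Lemma}\label{l4}
Under \eqref{set},
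$$|F^+|\le L^C\ell,\qquad|H^+|\le\frac{C\ka^{2/3}L^3}{(\rho+\ell)^2},\qquad|\tilde U^+|\le\frac{C\ka}{1+|y|}.$$
\end{Lemma}

\begin{proof}
Let $\rho\le2\ell$. By \eqref{chi}-\eqref{S}, the first bracket in \eqref{F+} is $O(L^C)$, so the first line is $O(L^C\sigma)$. The second line is $O(L^C\ep^2/(\sigma\ell))$. Both are $O(L^C\ell)$. Also $|[\cL,\eta_\ell]\chi|\le C\ka^{2/3}L^3$. For $\rho\ge2\ell$ we have $|\cM(g)|\le L^C\ep^2(\rho^{-5}+\rho^{-2})$, and hence
\begin{equation}\label{out}
|\cM(g)|+|\cA(\eta/\xi)|\le C\rho^{-2}\qquad(\rho\ge2\ell).
\end{equation}
This proves the first two bounds.

For $\rho\le1$ and $i,j\in\{r,z\}$,
\begin{equation}\label{metric}
\partial_iD\cdot\partial_jD=\frac{4\ep^2}{S^2}\Re(\omega_i\bar\omega_j),\qquad|\partial_\theta D|=\frac{2\ep|\zeta N|}S,
\end{equation}
while
\begin{equation}\label{Dfar}
|D-e_3|+\rho|\nabla D|\le L^C\ep\qquad(\rho\ge1).
\end{equation}
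Let $e_0=4\ep^2\sigma^{-4}$, so that $\int e_0\,dA=4\pi$. Since $V_r+iV_z=\hat b+1/r$, \eqref{S} yields
\begin{equation}\label{f0}
f=f_0+O(\lambda L^C\ep^2\sigma^{-3}),\qquad f_0=-\lambda\eta e_0\Big(\frac1R+\hat b\Big).
\end{equation}
The choice of $c_1$ gives $\int\eta_\ell e_0(\hat b+F)\,dA=0$, and $\int_{\rho\ge\ell}e_0\,dA\le C\ep$. Therefore
\begin{equation}\label{tot}
\int f_0\,dA=-\frac{4\pi\lambda}R+O(\lambda\ep^{1/3}).
\end{equation}
By scaling, $\int e_0'\,\big|\log(\sigma/|\xi-\xi'|)\big|\,dA'\le C$ for all $\xi$. So Lemma \ref{l3} gives
$$\cS[f_0,0]=\frac\ka R\log\sigma\;e_r+O(\ka)=U_0+O(\ka)\qquad(\rho\le\tfrac52),$$
and $|\cS[f_0,0]|\le C\ka/(1+|y|)$ for $\rho\ge\frac52$. The remainder in \eqref{f0} contributes at most $\ka L^C\ep/(1+|y|)$. Finally, $|U|\le C\ka^{2/3}(1+|\log\rho|)$ for $\rho\le2$. Thus \eqref{K} and \eqref{Dfar} give $\mathcal K_\mu\cF\le C\ka^{4/3}/(1+|y|)$.
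\end{proof}

\subsection{The fixed point}
Fix $\mu$ and a small $\ka$. We regard $\tilde U$ as a point of $C_{\rm loc}(\R^3)$. After division by their bounds in \eqref{set}, we regard $F$ and $H$ as points of unit balls of $L^\infty$, with the weak-$*$ topology. The unknowns then range over a closed convex set. By Lemma \ref{l4}, the map
$$(R,\beta,\tilde U,F,H)\mapsto(R^+,\beta^+,\tilde U^+,F^+,H^+)$$
sends this set into itself. Its image is relatively compact, because the fields $\tilde U^+$ are locally uniformly H\"older continuous.

The map is continuous. Indeed, along a convergent sequence of unknowns, $c_1$ and $c_2$ converge. The functions $\chi$ and $\va e^{i\theta}$ are bounded in $W^{2,q}_{\rm loc}$. They converge in $C^1_{\rm loc}$, by the formula in Lemma \ref{l1} and the uniqueness in Lemma \ref{l2}. So $F^+,H^+,f,\cF$ converge almost everywhere under uniform bounds, and $\tilde U^+$ converges locally uniformly.

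The Schauder-Tychonoff theorem now provides a fixed point, which we keep from here on. It satisfies \eqref{mod}, and $U=\cS[f,\cF]$. By \eqref{force}, it also satisfies \eqref{P1}. In particular $\Dv U=0$.

By \eqref{c}, $c_1<0$ if $R=3$ and $c_1>0$ if $R=6$. In either case $R^+\ne R$. Hence $3<R<6$, and $R^+=R$ gives
\begin{equation}\label{c1}
c_1=0,\qquad\frac R2-\frac1R-\beta=o(1).
\end{equation}

\section{The Self-Similar Solution}

In this section we prove that $c_2=0$ and complete the proof of Theorem \ref{T1}. The sign of $c_2$ will be read off from a Pohozaev identity. This requires the first correction to $g=1/\xi$ on all scales between $\ep$ and $1$.

\subsection{Expansion between the scales}
Set
$$\rho_0=\ep L^{20},\qquad\rho_1=L^{-20},\qquad\alpha=\frac\ka R\log\frac\rho\ep,\qquad\phi=g-\frac\eta\xi=\va-\frac{\tilde\chi}{\xi\zeta}.$$
By \eqref{b} and \eqref{c1}, $\hat b=b=\alpha+o(1)$ for $2\ep\le\rho\le L^{-10}$. Since $\Dv U=0$,
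\begin{equation}\label{divb}
\Dv_\xi b=1+\frac1{r^2}-\frac{U_r}r,
\end{equation}
which is bounded for $\rho\le2$. From \eqref{chi} and \eqref{phi},
\begin{gather}
|\phi|+\rho|\nx\phi|\le CL^5\qquad(\ep\le\rho\le2),\label{crude}\\
|\phi-\va|+\rho|\nx\phi|=o(1)\qquad(\rho=\rho_0).\label{start}
\end{gather}

\begin{Lemma}\label{l5}
Uniformly for $\rho_0\le\rho\le\rho_1$,
$$\nx\phi=\alpha\,\nx\Big(\frac{\bar\xi}{4\xi}+\frac12\log\rho\Big)+o(1/\rho).$$
\end{Lemma}

\begin{proof}
We work on the larger annulus $\ep L^{10}\le\rho\le L^{-10}$. There $\nx g\cdot\nx g=4\partial g\,\bar\partial\phi$, so \eqref{crude} gives $|\cM(g)|\le CL^5\ep^2\rho^{-4}$. Equation \eqref{g} becomes
$$\rho^2\Dx\phi=-\alpha e^{-2i\vartheta}+o(1).$$
Let $\phi_0(\rho)$ be the angular mean of $\phi$, and $\phi^\perp=\phi-\phi_0-\frac14\alpha e^{-2i\vartheta}$. Since $\alpha$ is affine in $\tau=\log\rho$, we have $(\partial_\tau^2+\partial_\vartheta^2)\phi^\perp=o(1)$. On functions of zero angular mean, the Green's function of the cylinder decays like $e^{-|\tau-\tau'|}$. Moreover $|\phi^\perp|\le CL^5$, and the interval $[\log\rho_0,\log\rho_1]$ is at distance $10\log L$ from the ends. Therefore $|\phi^\perp|+\rho|\nx\phi^\perp|=o(1)$ for $\rho_0\le\rho\le\rho_1$.

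For the mean, write \eqref{g} as
$$\Dv_\xi(\nx g-gb)=(m-\Dv_\xi b)g+\cM(g).$$
The right side has norm $o(1)$ in $L^1(\{\rho_0\le\rho\le\rho_1\})$. The flux of $\nx g-gb$ through the circle of radius $\rho$ is
$$2\pi\rho\,\partial_\rho\phi_0-\int_0^{2\pi}\alpha e^{-i\vartheta}\cos\vartheta\,d\vartheta+o(1)=2\pi\rho\,\partial_\rho\phi_0-\pi\alpha+o(1).$$
At $\rho=\rho_0$ this is $o(1)$, by \eqref{start} and $\alpha(\rho_0)=o(1)$. Hence $\rho\,\partial_\rho\phi_0=\frac12\alpha+o(1)$ on the whole interval.
\end{proof}

\begin{Lemma}\label{l6}
We have $|\phi|+\rho|\nx\phi|\le C\log^2L$ for $\rho_1\le\rho\le2$, and $|\va|\le CL$ for $\rho\le\rho_0$.
\end{Lemma}

\begin{proof}
Let $\tilde\phi=\phi+\eta_{\rho_1/2}\,(\phi_0(\rho_1)-\phi)$. This function is constant for $\rho\le\rho_1/2$ and equals $\phi$ for $\rho\ge\rho_1$. In between, $|\phi-\phi_0(\rho_1)|+\rho|\nx\phi|\le C$ by Lemma \ref{l5}. Together with \eqref{out} and \eqref{crude}, this gives $|\cA\tilde\phi|\le C(\rho+\rho_1)^{-2}$. Lemma \ref{l2} with $l=\rho_1$, including its uniqueness statement, proves the first bound. Integrating Lemma \ref{l5} then gives $|\phi|\le CL$ at $\rho=\rho_0$. The second bound follows from \eqref{start} and \eqref{phi}.
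\end{proof}

\subsection{The equation for the thickness}

\begin{Lemma}\label{l7}
With $\Phi$ as in \eqref{red},
$$C_1c_2=\pi\ep L\,\big(\Phi(R,\beta)+o(1)\big).$$
\end{Lemma}

\begin{proof}
Restrict $D$ to the half-plane $\theta=0$, and let $\mathcal P=\Dx D\cdot\rho\,\partial_\rho D$. The planar tensor $\nx D\odot\nx D-\frac12|\nx D|^2I$ is trace-free, and its divergence is $(\nx D)^\top\Dx D$. Testing it with the vector field $\eta\xi$ and using Lemma \ref{l6}, we get
\begin{equation}\label{poh}
\Big|\int\eta\,\mathcal P\,dA\Big|\le C\int_{1\le\rho\le2}|\nx D|^2dA\le C\ep^2\log^4L.
\end{equation}
On the other hand, by \eqref{g},
$$\mathcal P=\frac{4\ep^2}{(1+\ep^2|g|^2)^2}\Re\big[(\hat b\cdot\nx g+\tilde mg)\,\overline{\rho\,\partial_\rho g}\,\big],\qquad\tilde m=m-\frac{2\ep^2|g|^2}{r^2(1+\ep^2|g|^2)}.$$
We compare $\mathcal P$ with $\mathcal P_0=e_0\Re(\hat b\bar\xi)$ in three regions.

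\emph{The core $\rho\le\rho_0$.} Here $\Lambda\le C\log L$. By \eqref{chi}, \eqref{phi} and Lemma \ref{l6},
$$\omega=\nx\xi+O(\sigma\log^3L),\qquad S=\sigma^2\big(1+O(\sigma\log^3L+L\ep^2/\sigma)\big).$$
So \eqref{metric} and \eqref{bhat} give
$$|\mathcal P-\mathcal P_0|\le Ce_0\,\ka^{2/3}\log L\,(\sigma^2\log^3L+L\ep^2)+C\ep^2\sigma^{-2}.$$
The integral of the right side over the core is $o(\ep^2L)$.

\emph{The region $\rho_1\le\rho\le2$.} Lemma \ref{l6} gives $|\mathcal P-\mathcal P_0|\le C\ep^2\rho^{-2}\log^4L$. The integral is again $o(\ep^2L)$.

\emph{The region $\rho_0\le\rho\le\rho_1$.} By \eqref{crude}, the factor $4\ep^2(1+\ep^2|g|^2)^{-2}$ equals $e_0\rho^4(1+o(\rho))$. Also $e_0\rho^4=4\ep^2(1+o(1))$ and $\Re\tilde m=R^{-2}+o(1)$. Substituting $g=1/\xi+\phi$, we find
$$\mathcal P-\mathcal P_0=-4\ep^2\Big[\Re\Big(\frac{b\cdot\nx\phi}{\bar\xi}+\frac b{\xi^2}\,\overline{\rho\,\partial_\rho\phi}\Big)+\frac1{R^2\rho^2}+o(\rho^{-2})\Big].$$
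By Lemma \ref{l5},
$$b\cdot\nx\phi=\alpha^2\Big(\frac1{2\xi}+\frac1{4\bar\xi}-\frac{\bar\xi}{4\xi^2}\Big)+o(1/\rho),\qquad\rho\,\partial_\rho\phi=\frac\alpha2+o(1).$$
Thus the angular mean of $\mathcal P-\mathcal P_0$ is $-4\ep^2\rho^{-2}(\frac12\alpha^2+R^{-2}+o(1))$.

Since $\int_{\rho_0}^{\rho_1}\alpha^j\,d\rho/\rho=L\beta^j/(j+1)+o(L)$ for $j=0,1,2$, the three regions together give
\begin{equation}\label{p1}
\int\eta(\mathcal P-\mathcal P_0)\,dA=-8\pi\ep^2L\Big(\frac{\beta^2}6+\frac1{R^2}+o(1)\Big).
\end{equation}
Next, by the divergence theorem,
$$\int\eta\,\mathcal P_0\,dA=-4C_1\ep c_2+\int_0^2\eta\,e_0\,\rho\Big(\int_{|\xi'|<\rho}\Dv_\xi b\;dA'\Big)d\rho.$$
For $\rho_0\le\rho\le\rho_1$, \eqref{divb} shows that the inner integral is
$$\pi\rho^2\Big(1+\frac1{R^2}+\frac{\beta-\alpha}R+o(1)\Big).$$
The other radii contribute $O(\ep^2\log L)$. Hence
\begin{equation}\label{p2}
\int\eta\,\mathcal P_0\,dA=-4C_1\ep c_2+4\pi\ep^2L\Big(1+\frac1{R^2}+\frac\beta{2R}+o(1)\Big).
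\end{equation}
Adding \eqref{p1} and \eqref{p2} and using \eqref{poh}, we obtain the lemma.
\end{proof}

\subsection{The fixed point is a solution}
For $R\in[3,6]$ we have $\Phi(R,\frac32)\ge\frac14$ and $\Phi(R,\frac52)\le-\frac23$. By Lemma \ref{l7}, $c_2>0$ if $\beta=\frac32$ and $c_2<0$ if $\beta=\frac52$. Both cases contradict $\beta^+=\beta$. So $\beta$ is an interior point, and $c_2=0$.

Consequently $V=\frac12y+U$, and $(U,D)$ solves \eqref{P}. It is smooth by elliptic regularity. Part (2) of Theorem \ref{T1} and the bound in part (1) follow from Lemma \ref{l4} and \eqref{Dfar}. The first assertion of part (3) follows from \eqref{chi} and \eqref{phi}.

By \eqref{c1} and Lemma \ref{l7}, every limit of $(R,\beta)$ as $\ka\to0$ solves \eqref{red}. Now
$$\Phi\Big(R,\frac R2-\frac1R\Big)=-\frac{R^4-19R^2+22}{12R^2},$$
and the only root with $R\ge3$ is $R^2=\frac12(19+\sqrt{273})$. Since $\ka L=\beta R=\frac12R^2-1+o(1)$, part (3) is proved.

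\subsection{Behavior at infinity}\label{far}
Let $\bar\u,\bar\d$ be given by \eqref{ss}, and put $\rr=|x|+\sqrt{-t}$. In the next lemma and in Section 6, constants may depend on $\mu$ and $\lambda$. We have
\begin{equation}\label{typeI}
|\bar\u|+|\nabla\bar\d|\le C/\rr.
\end{equation}

\begin{Lemma}\label{l8}
For every compact $K\subset\R^3\setminus\{0\}$, the functions $\bar\u$, $\bar\d$, $\partial_t\bar\u$, $\partial_t\bar\d$ and the pressure are bounded on $K\times(-1,0)$, together with all their spatial derivatives.
\end{Lemma}

\begin{proof}
The field $\bar\u$ is the Duhamel integral, from time $-\infty$, of the divergence of a stress bounded by $C\rr^{-2}$. The pressure is a singular integral of this stress. In both integrals, the part coming from outside a neighborhood of $K$ has bounded spatial derivatives on $K$. Suppose that $(\bar\u,\nabla\bar\d)$ is bounded in $L^\infty_tC^s_x$ near $K$. Then the remaining part of the Duhamel integral, and interior estimates for \eqref{e1b}, give a bound in $L^\infty_tC^{s+1/2}_x$ on a smaller neighborhood. We start from \eqref{typeI} and iterate. The pressure and the time derivatives are then bounded by means of the equations.
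\end{proof}

Thus $U_\infty=\lim_{t\to0}\bar\u(\cdot,t)$ exists, is smooth away from the origin, and is homogeneous of degree $-1$. Moreover $|\bar\u-U_\infty|\le C|t|$ on $|x|=1$, which means that $U=U_\infty+O(|y|^{-3})$.

To see that $U_\infty\not\equiv0$, we use the divergence-free fields
$$\Psi_s=\curl(zrG_se_\theta),\qquad G_s=s^{-7/2}e^{-|x|^2/(4\mu s)},$$
where $r,\theta,z$ now refer to $x$. They satisfy $\partial_s\Psi_s=\mu\Delta\Psi_s$, because $zre_\theta$ is a harmonic polynomial of degree two. We have $\Psi_s=-rG_se_r$ on $\{z=0\}$, and $|\nabla\Psi_s|\le Cs^{-7/2}e^{-|x|^2/(8\mu s)}$ with an absolute constant. Testing \eqref{e1a} with $\Psi_{1-t}$ on $(-\infty,0)$ and using \eqref{force} gives
$$\int U_\infty\cdot\Psi_1\,dx=\int_0^\infty\!\!\int\big[f(y)\cdot\Psi_{1+s}(\sqrt s\,y)-\sqrt s\,\cF(y):(\nabla\Psi_{1+s})(\sqrt s\,y)\big]\,dy\,ds.$$
By \eqref{f0} and \eqref{tot}, the contribution of $f$ is
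$$8\pi^2\lambda R\int_0^\infty\frac{\sqrt s}{(1+s)^{7/2}}\exp\Big(-\frac{sR^2}{4\mu(1+s)}\Big)ds+o(\lambda)\ge c(M)\lambda.$$
By part (2) of the theorem and \eqref{Dfar}, the contribution of $\cF$ is at most $C(M)\sqrt\mu\,(\ka^2+\lambda\ep)$. This is $o(\lambda)$, since $1/M\le\mu\le M/\ka$. Hence $U_\infty\not\equiv0$, and Theorem \ref{T1} is proved.

\section{Finite-Time Blow-up}

In this section we prove Theorem \ref{T2}. We place the blow-up at $(x,t)=(0,0)$, and dilate $\Omega$ so that it contains the ball $B_4$. The solution is constructed on an interval $[t_0,0)$, where $t_0=-e^{-j_0}$ and $j_0$ is a large integer. Constants do not depend on $t_0$.

\subsection{Removal of the constraint}
For $n\in\R^3\setminus\{0\}$ put $\d=n/|n|$. The \emph{free problem} with source $\G=(\cF,\cN)$ is
\begin{equation}\label{free}
\partial_tv-\mu\Delta v+\nabla p=\Dv\cF,\qquad\Dv v=0,\qquad\partial_t\psi-\Delta\psi=\cN,
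\end{equation}
with $(v,\partial_\nu\psi)=(0,0)$ on the boundary, understood in the mild sense. We look for $Z=(\u,n)$ solving \eqref{free} with the source
$$\Q(Z)=\big(-\u\otimes\u-\lambda\nabla\d\odot\nabla\d,\ \ |n|(|\nabla\d|^2\d-\u\cdot\nabla\d)-2\nabla|n|\cdot\nabla\d\big).$$
The equation for $n$ then reads
$$|n|\big(\partial_t\d+\u\cdot\nabla\d-\Delta\d-|\nabla\d|^2\d\big)+\d\,(\partial_t-\Delta)|n|=0.$$
The two terms are orthogonal, so $(\u,\d)$ solves \eqref{e1} with the boundary conditions in \eqref{ibc}. Note that $\Q$ is a quadratic form in $(\u,\nabla n)$ whose coefficients are smooth functions of $n$.

We use the standard estimates for the Stokes semigroup $e^{-tA}$ and the Neumann heat semigroup (cf.\ \cite{Giga}). Let $\mathbb P$ be the Helmholtz projection. For $0<t\le1$, $1<p<\infty$, $p\le q\le\infty$ and $k=\frac32(\frac1p-\frac1q)$,
\begin{equation}\label{semi}
\|e^{-tA}\mathbb P\Dv\cF\|_{L^q}+\|\nabla e^{t\Delta}\cN\|_{L^q}+t^{-1/2}\|e^{t\Delta}\cN\|_{L^q}\le Ct^{-\frac12-k}\|\G\|_{L^p}.
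\end{equation}
These semigroups are also bounded in the norms $\|v\|_{L^p}$, $\|\nabla\psi\|_{L^p}$ and $\|\psi\|_{L^\infty}$.

\subsection{The linearized problem}
For $h=(v,\psi)$ and for a source $\G$, let
$$\|h\|_t=\|v\|_{L^5}+\|\nabla\psi\|_{L^5}+|t|^{-1/5}|\psi(0)|,\qquad\|\G\|_Y=\sup_{t_0<t<0}|t|^{\frac15+a}\|\G(t)\|_{L^{5/2}}.$$
Let $\cB$ be the derivative of $\Q$ at $\bar Z=(\bar\u,\bar\d)$. By \eqref{typeI},
$$|\cB h|\le C\rr^{-1}(|v|+|\nabla\psi|)+C\rr^{-2}|\psi|.$$
Morrey's inequality $|\psi(x)-\psi(0)|\le C|x|^{2/5}\|\nabla\psi\|_{L^5}$ and H\"older's inequality give
\begin{equation}\label{B}
\|\cB h\|_{L^{5/2}(\R^3)}\le C|t|^{-1/5}\|h\|_t,\qquad\|\cB h\|_{L^{5/2}(\R^3\setminus B_1)}\le C\|h\|_t.
\end{equation}

\begin{Lemma}\label{l9}
There are $a\in(0,\frac15)$ and a linear map $\G\mapsto h_1$ such that $h_1$ solves the free problem on $\R^3\times[t_0,0)$ with source $\cB h_1+\G$, and
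$$\|h_1(t)\|_t\le C|t|^{-a}\|\G\|_Y.$$
\end{Lemma}

\begin{proof}
Let $E$ be the Banach space of pairs $h$ with $\Dv v=0$ and $\|h\|_{-1}<\infty$. The rescaling $h\mapsto(\sqrt{|t|}\,v,\psi)(\sqrt{|t|}\,\cdot)$ maps $h$ to an element of $E$ of norm $|t|^{1/5}\|h\|_t$. By \eqref{semi} and \eqref{B}, the linear equation is well posed in $E$ on $[-1,-1/e]$. Let $\mathsf M:E\to E$ be its evolution over this interval, with $\G=0$, followed by the rescaling.

If $\cB$ is omitted, $\mathsf M$ is the sum of an operator of norm at most $e^{-1/5}$ and an operator of finite rank, which accounts for the value $\psi(0)$. The Duhamel term containing $\cB$ is compact. Indeed, its parts coming from large $|x'|$ and from times $t'$ close to $-1/e$ have small norm. On the remaining compact set of points $(x',t')$, the kernels are continuous functions with values in $E$. Hence the essential spectral radius of $\mathsf M$ is at most $e^{-1/5}$. We can therefore choose $a\in(0,\frac15)$ so that the circle of radius $e^{a-1/5}$ misses the spectrum. Let $P_s$ and $P_u$ be the spectral projections for its inside and its outside.

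The equation is invariant under scaling. So the rescaled values $h^j$ of a solution at the times $-e^{-j}$ obey $h^{j+1}=\mathsf Mh^j+g^j$, where $g^j$ is linear in $\G$ and $\|g^j\|_E\le Ce^{(a-1/5)j}\|\G\|_Y$. The sequence
$$h^j=\sum_{j_0\le i<j}\mathsf M^{j-1-i}P_sg^i-\sum_{i\ge j}\mathsf M^{j-1-i}P_ug^i\qquad(j\ge j_0)$$
solves this recursion and satisfies the same bound as $g^j$. We let $h_1$ be the solution which starts from $h^{j_0}$.
\end{proof}

Next we pass to $\Omega$. Sources on $\Omega$ are extended by zero.

\begin{Lemma}\label{l10}
There is a linear map $\G\mapsto h=(v,\psi)$ such that $h$ solves the free problem on $\Omega\times[t_0,0)$ with source $\cB h_1+\G$, and for $\|\G\|_Y\le1$,
$$\|h(t)\|_t\le C|t|^{-a},\qquad\|\psi(t)\|_{L^\infty}\le C|t_0|^{-a},\qquad\|\cB(h-h_1)\|_{L^{5/2}(B_1)}\le C|t|^{-a}.$$
\end{Lemma}

\begin{proof}
Let $\Theta\in C_c^\infty(B_4)$ equal $1$ on $B_3$. We solve the free problem with the data $(\mathbb P(\Theta v_1),\Theta\psi_1)$ at time $t_0$. We have
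$$\int_{t_0}^t(t-t')^{-4/5}|t'|^{-1/5-a}dt'\le C|t|^{-a},\qquad\int_{t_0}^t(t-t')^{-3/5}|t'|^{-1/5-a}dt'\le C.$$
So \eqref{semi} and \eqref{B} give the stated bounds for $\|v\|_{L^5}$, $\|\nabla\psi\|_{L^5}$ and $\|\psi\|_{L^\infty}$.

In $B_3$, the functions $\psi-\psi_1$ and $\curl(v-v_1)$ solve homogeneous heat equations and vanish at time $t_0$. Also $h-h_1$ is bounded in $L^1(B_3\times(t_0,0))$. By interior estimates, these two functions and their derivatives are bounded on $B_2\times(t_0,0)$. Since $v-v_1$ is divergence-free,
$$\|v-v_1\|_{L^\infty(B_1)}\le C\|\curl(v-v_1)\|_{L^\infty(B_2)}+C\|v-v_1\|_{L^1(B_2)}\le C|t|^{-a}.$$
We now subtract from $\psi$ the constant $\lim_{t\to0}(\psi-\psi_1)(0,t)$. This does not affect \eqref{free}, and it gives $|\psi-\psi_1|\le C(|x|+|t|)$ on $B_1$. The bound for $\psi(0,t)$ follows. Finally, $|\cB(h-h_1)|\le C|t|^{-a}/\rr$ on $B_1$, and $|x|^{-1}\in L^{5/2}(B_1)$.
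\end{proof}

\subsection{The nonlinear problem}
We cut off $\bar\u$ and $\bar\d-e_3$ in the annulus $1<|x|<2$, and restore the divergence condition there with Bogovskii's operator (cf.\ \cite{Galdi}). The result $Z_c$ equals $\bar Z$ on $B_1$ and $(0,e_3)$ outside $B_2$. By \eqref{Dfar}, its second component has length between $\frac34$ and $1$ when $|t_0|$ is small.

By Lemma \ref{l8}, the errors in both equations are bounded and supported in the annulus. We write the error $e$ in the momentum equation as $\Dv\nabla\Delta^{-1}e$. Then $Z_c$ solves the free problem in $\Omega$ with a source $\Q(Z_c)-{\bf R}$, where $\|{\bf R}(t)\|_{L^{5/2}}\le C$.

Let $\cB_c$ be the derivative of $\Q$ at $Z_c$, and let $h_1,h$ be associated with $\G$ by Lemmas \ref{l9} and \ref{l10}. Then $Z=Z_c+h$ is a solution provided that
\begin{equation}\label{fp}
\G={\bf R}+\big[\cB_ch-\cB h_1\big]+\big[\Q(Z_c+h)-\Q(Z_c)-\cB_ch\big].
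\end{equation}
We solve \eqref{fp} in the ball $\|\G\|_Y\le|t_0|^{1/5}$. On this ball, $\|\psi\|_{L^\infty}\le C|t_0|^{1/5-a}$ is small.

The first term satisfies $\|{\bf R}\|_Y\le C|t_0|^{1/5+a}$. The second term is linear in $\G$. It equals $\cB(h-h_1)$ on $B_1$, and outside $B_1$ the coefficients of $\cB_c$ are bounded and compactly supported. By Lemma \ref{l10} and \eqref{B}, its norm in $Y$ is at most $C|t_0|^{1/5}\|\G\|_Y$.

The third term vanishes at $h=0$. With $w=|v|+|\nabla\psi|$, its derivative in the direction $\dot h=(\dot v,\dot\psi)$ is bounded pointwise by
$$C\Big(w+\frac{|\psi|}\rr\Big)(|\dot v|+|\nabla\dot\psi|)+C\Big(w^2+\frac w\rr+\frac{|\psi|}{\rr^2}\Big)|\dot\psi|.$$
We use H\"older's inequality, the estimates which gave \eqref{B}, and the $L^\infty$ bounds for $\psi$ and $\dot\psi$. They show that this term is Lipschitz on the ball, with constant $C|t_0|^{1/5-a}$.

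For small $|t_0|$, the right side of \eqref{fp} is therefore a contraction of the ball into itself. We obtain a mild solution $Z=(\u,n)$ with $\frac12\le|n|\le2$ and $(\u,\nabla n)\in C([t_0,0);L^5)$. Since $5>3$, the usual bootstrap with \eqref{semi} and Schauder estimates shows that $Z$ is smooth on $\overline\Omega\times(t_0,0)$.

At time $t_0$, the $L^2$ norm of $(\u,\nabla n)$ is bounded by a constant independent of $\Omega$. This follows from \eqref{typeI}, Lemma \ref{l9} and the form of the data in Lemma \ref{l10}. Moreover $(\u,\nabla n)\in C([t_0,0);L^2)$. This is clear if $\Omega$ is bounded; if $\Omega=\R^3$, \eqref{semi} gives first $L^{5/2}$ and then $L^2$. We take as initial time some $t_1>t_0$ close to $t_0$. Undoing the dilation of $\Omega$ multiplies the energy by the scale factor, which may be taken as small as we wish. So the initial energy can be made less than $\delta$.

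\subsection{The rates of blow-up}
The difference $(\u,\nabla n)-(\bar\u,\nabla\bar\d)$ is $O(|t|^{-a})$ in $L^5(\Omega)$. On $B_1$ we have
$$|\nabla\d-\nabla\bar\d|\le C(|\nabla\psi|+|\psi|/\rr),$$
and Morrey's inequality gives $\|\psi/\rr\|_{L^5(B_1)}\le C\big|\log|t|\big|\,\|h\|_t$. Outside $B_1$, both gradients are $O(|t|^{-a})$ in $L^5$. This proves part (1), with a slightly larger $a$.

In particular, $\|(\u,\nabla n)(t)\|_{L^5}\le C|t|^{-1/5}$. We apply Duhamel's formula on $(2t,t)$ twice, with $(p,q)=(\frac52,10)$ and then $(p,q)=(5,\infty)$ in \eqref{semi}. This gives part (2).

By part (1), $\sqrt{|t|}\,\u(\sqrt{|t|}\,\cdot,t)\to U\not\equiv0$ in $L^5_{\rm loc}$, which gives part (3) for $q>3$. For $q=3$, consider the ball $|x|\le|t|^{5a/2}$. On it, $\u-\bar\u$ is bounded in $L^3$ by H\"older's inequality. Since $5a/2<1/2$ and $U_\infty\not\equiv0$,
$$\int_{|x|\le|t|^{5a/2}}|\bar\u|^3dx=\int_{|y|\le|t|^{5a/2-1/2}}|U|^3dy\ge c\,\big|\log|t|\big|.$$
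This proves Theorem \ref{T2}.

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, \emph{Gluing non-unique Navier-Stokes solutions}, Ann. PDE 9 (2023), Paper No. 17.

\bibitem{BW} J. Bang, C. Wang, \emph{On rigidity of the steady Ericksen-Leslie system}, arXiv:2502.05326.

\bibitem{Bo} E. B. Bogomol'nyi, \emph{The stability of classical solutions}, Soviet J. Nuclear Phys. 24 (1976), 449--454.

\bibitem{CSTY} C.-C. Chen, R. M. Strain, T.-P. Tsai, H.-T. Yau, \emph{Lower bounds on the blow-up rate of the axisymmetric Navier-Stokes equations II}, Comm. Partial Differential Equations 34 (2009), 203--232.

\bibitem{CRS} C. Collot, P. Rapha\"el, J. Szeftel, \emph{On the stability of type I blow up for the energy super critical heat equation}, Mem. Amer. Math. Soc. 260 (2019).

\bibitem{Cox} R. G. Cox, \emph{The motion of long slender bodies in a viscous fluid. Part 1}, J. Fluid Mech. 44 (1970), 791--810.

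\bibitem{DPPW} J. D\'avila, M. del Pino, C. Pesce, J. Wei, \emph{Blow-up for the 3-dimensional axially symmetric harmonic map flow into $S^2$}, Discrete Contin. Dyn. Syst. 39 (2019), 6913--6943.

\bibitem{DPW} J. D\'avila, M. del Pino, J. Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. 219 (2020), 345--466.

\bibitem{Er} J. L. Ericksen, \emph{Hydrostatic theory of liquid crystals}, Arch. Rational Mech. Anal. 9 (1962), 371--378.

\bibitem{ESS} L. Escauriaza, G. Seregin, V. \v Sver\'ak, \emph{$L_{3,\infty}$-solutions of Navier-Stokes equations and backward uniqueness}, Russian Math. Surveys 58 (2003), 211--250.

\bibitem{Fan} H. Fan, \emph{Existence of the self-similar solutions in the heat flow of harmonic maps}, Sci. China Ser. A 42 (1999), 113--132.

\bibitem{Galdi} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier-Stokes Equations}, 2nd ed., Springer, 2011.

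\bibitem{Giga} Y. Giga, \emph{Solutions for semilinear parabolic equations in $L^p$ and regularity of weak solutions of the Navier-Stokes system}, J. Differential Equations 62 (1986), 186--212.

\bibitem{HLLW} T. Huang, F. Lin, C. Liu, C. Wang, \emph{Finite time singularity of the nematic liquid crystal flow in dimension three}, Arch. Ration. Mech. Anal. 221 (2016), 1223--1254.

\bibitem{KNSS} G. Koch, N. Nadirashvili, G. Seregin, V. \v Sver\'ak, \emph{Liouville theorems for the Navier-Stokes equations and applications}, Acta Math. 203 (2009), 83--105.

\bibitem{LLWWZ} C.-C. Lai, F. Lin, C. Wang, J. Wei, Y. Zhou, \emph{Finite time blowup for the nematic liquid crystal flow in dimension two}, Comm. Pure Appl. Math. 75 (2022), 128--196.

\bibitem{LR} Z. Lei, X. Ren, \emph{A simplified proof of finite-time blowup of Navier-Stokes with smooth forcing}, arXiv:2611.41379.

\bibitem{Leray} J. Leray, \emph{Sur le mouvement d'un liquide visqueux emplissant l'espace}, Acta Math. 63 (1934), 193--248.

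\bibitem{Le} F. M. Leslie, \emph{Some constitutive equations for liquid crystals}, Arch. Rational Mech. Anal. 28 (1968), 265--283.

\bibitem{LiW} X. Li, D. Wang, \emph{Global solution to the incompressible flow of liquid crystals}, J. Differential Equations 252 (2012), 745--767.

\bibitem{Lin} F. Lin, \emph{Nonlinear theory of defects in nematic liquid crystals; phase transition and flow phenomena}, Comm. Pure Appl. Math. 42 (1989), 789--814.

\bibitem{LLW} F. Lin, J. Lin, C. Wang, \emph{Liquid crystal flows in two dimensions}, Arch. Ration. Mech. Anal. 197 (2010), 297--336.

\bibitem{LL} F. Lin, C. Liu, \emph{Nonparabolic dissipative systems modeling the flow of liquid crystals}, Comm. Pure Appl. Math. 48 (1995), 501--537.

\bibitem{LW} F. Lin, C. Wang, \emph{Global existence of weak solutions of the nematic liquid crystal flow in dimension three}, Comm. Pure Appl. Math. 69 (2016), 1532--1571.

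\bibitem{NRS} J. Ne\v cas, M. R\r{u}\v zi\v cka, V. \v Sver\'ak, \emph{On Leray's self-similar solutions of the Navier-Stokes equations}, Acta Math. 176 (1996), 283--294.

\bibitem{OAI} OpenAI, \emph{Finite time blowup for Navier-Stokes}, preprint, 2026.

\bibitem{So} V. A. Solonnikov, \emph{Estimates for solutions of a non-stationary linearized system of Navier-Stokes equations}, Trudy Mat. Inst. Steklov. 70 (1964), 213--317.

\bibitem{Ts} T.-P. Tsai, \emph{On Leray's self-similar solutions of the Navier-Stokes equations satisfying local energy estimates}, Arch. Rational Mech. Anal. 143 (1998), 29--51.

\end{thebibliography}

\end{document}
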